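\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{{\mathbb R}}
\def\AA{{\mathbb A}}
\def\SS{{\mathbb S}}
\def\cS{{\cal S}}
\def\cM{{\cal M}}
\def\one{{\bf 1}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{A Sharp Bound for Maximal Singular Integrals\\ along Arbitrary Subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Sigma$ be an arbitrary set of $N$ linear subspaces of $\R^n$, each of dimension $d$ and codimension $k=n-d\geq 2$. Apply a $d$-dimensional Calder\'on--Zygmund operator along each subspace, and take the pointwise maximum. We show that the resulting operator has norm
$$O\left(N^{\frac{k+1-p}{kp}}\right)$$
on $L^p(\R^n)$ for every $1<p\leq 2$, and that this is {\it optimal up to the constant factor}. In particular, the worst-case $L^2$ norm is $\Theta\left(N^{1/2-1/(2k)}\right)$. The operators may differ from one subspace to another and need not be convolutions. The bound also holds for their maximal truncations, and for rough homogeneous kernels.

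Sharp bounds for arbitrary sets $\Sigma$ were known in codimension one. In higher codimension, Kim and Pramanik treated the Hilbert transform along lines with a loss of $N^{\epsilon}$, and raised the problem of removing this loss.

The proof rests on a maximal inequality that gains a power of $\alpha$ when each subspace is only used on a set of density less than $\alpha$. We obtain it from hierarchical cuttings of the space of directions, which are adapted to the Fourier transform of the given function.
\end{abstract}

\section{Introduction}

\subsection{Singular integrals along subspaces}

Let $1\leq d<n$, and denote $k:=n-d$. Suppose that $\sigma\subset\R^n$ is a $d$-dimensional linear subspace, equipped with a linear isometry $O_\sigma:\R^d\to\sigma$ and with an operator $T^\sigma$ that acts on functions on $\R^d$. Applying $T^\sigma$ separately on every translate of $\sigma$ yields an operator $T_\sigma$ on $\R^n$:
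$$
T_\sigma f(z+O_\sigma y):=T^\sigma\left[f(z+O_\sigma\,\cdot\,)\right](y),\qquad z\in\sigma^\perp,\ y\in\R^d.
$$
For example, if $T^\sigma$ is the convolution with a singular kernel $K$, then $T_\sigma f(x)={\rm p.v.}\int f(x-O_\sigma y)K(y)\,dy$. For a finite set $\Sigma$ of such subspaces, the {\it maximal singular integral along $\Sigma$} is
$$
T_\Sigma f(x):=\max_{\sigma\in\Sigma}|T_\sigma f(x)|.
$$
The best studied instance is the {\it maximal directional Hilbert transform}, in which $d=1$ and $K(y)=1/(\pi y)$. Such operators are closely tied to the differentiation of integrals and to the Kakeya and Nikodym problems; see the recent survey of Di Plinio and Parissis \cite{Survey}.

Karagulyan \cite{Kar}, and \L aba, Marinelli and Pramanik \cite{LMP}, showed that the norm of the maximal directional Hilbert transform tends to infinity with $N=|\Sigma|$, however the directions are chosen. The basic problem is therefore to determine the worst-case growth in $N$, {\it with no assumption on the structure of $\Sigma$}. On $L^p$ the trivial bound is $O(N^{1/p})$.

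\subsection{Bounds for finite sets of directions and subspaces}

In codimension one the growth on $L^2$ is logarithmic. For the Hilbert transform in the plane, the bound $O(\log N)$ goes back to Christ, Duoandikoetxea and Rubio de Francia \cite{CDR}, and Demeter \cite{Dem10} extended it to H\"ormander--Mikhlin multipliers. Bakas, Di Plinio, Parissis and Roncal \cite{BDPR} obtained the sharp $L^2$ bound for such multipliers along hyperplanes of $\R^n$.

In codimension $k\geq 2$ the growth is polynomial. Sharp $L^2$ estimates were found for structured sets of lines: by Joonil Kim \cite{JoonilKim} for Cartesian products, and by Jongchon Kim \cite{JongchonKim} for equidistributed directions. For arbitrary sets, the following result was obtained by polynomial partitioning.

\begin{theorem}[Kim and Pramanik \cite{KP}]\label{Thm:KP}
For any $n\geq 3$ and $\epsilon>0$, the maximal Hilbert transform along any $N$ directions in $\R^n$ has norm $O_{n,\epsilon}\left(N^{\frac{n-2}{2(n-1)}+\epsilon}\right)$ on $L^2(\R^n)$.
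\end{theorem}

For $n=3$ they replaced $N^\epsilon$ by an iterated logarithm, and they raised the problem of eliminating the loss. Their argument uses that the multiplier of the Hilbert transform is piecewise constant, a property which general singular integrals do not have.

There is a parallel theory for positive averages, which begins with the planar theorem of Katz \cite{Katz}. In higher codimension, essentially sharp $L^2$ bounds for averages at a {\it single scale} were proved by Demeter \cite{Dem12} and by Di Plinio and Parissis \cite{DPVar,DPSub}. Very recently, Di Plinio and Parissis \cite{DPCurves} proved an $N^\epsilon$ bound for averages at all scales whose directions lie on an algebraic curve.

To our knowledge, the order of growth of $T_\Sigma$ over arbitrary sets $\Sigma$ has not been determined in any codimension $k\geq 2$.

\subsection{Main results}

We determine this order of growth for all $d\geq 1$, all $k\geq 2$, and all $1<p\leq 2$. Throughout the paper we denote $p':=p/(p-1)$ and
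$$
\gamma:=\frac{k+1-p}{kp},\qquad \kappa:=\frac{\gamma}{d+\gamma p'}.
$$
Notice that $0<\kappa<1/p'$. The only property of the operators $T^\sigma$ that we need is a sparse bound.

\medskip
\noindent{\bf Definition.} All cubes in $\R^d$ are closed and axis-parallel. For a cube $Q$, let $\av{\phi}_{s,Q}:=\left(|Q|^{-1}\int_Q|\phi|^s\right)^{1/s}$ and $\av{\phi}_Q:=\av{\phi}_{1,Q}$. A finite family $\cS$ of cubes is {\it sparse} if there exist pairwise disjoint measurable sets $E_Q\subseteq Q$, for $Q\in\cS$, with $|E_Q|\geq\eta|Q|$. Here $\eta=\eta(d)>0$ is a fixed, suitably small constant. An operator $T$ is {\it $(s,A)$-dominated} if all bounded, compactly supported functions $\phi,g$ on $\R^d$ satisfy
$$
\int|T\phi|\,|g|\leq A\cdot\sup_{\cS\ {\rm sparse}}\ \sum_{Q\in\cS}\av{\phi}_Q\av{g}_{s,Q}|Q|.
$$

\begin{theorem}\label{Thm:Main}
Let $1\leq d\leq n-2$, $1<p\leq 2$, and $1\leq s<1/(1-\kappa)$. There is a constant $C=C(n,d,p,s)$ so that the following holds.

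Let $\Sigma$ be any set of $N$ subspaces of dimension $d$ in $\R^n$, with arbitrary isometries $O_\sigma$ and arbitrary $(s,A)$-dominated operators $T^\sigma$. Then every bounded, compactly supported Borel function $f$ satisfies\footnote{We assume that the functions $T_\sigma f$ are measurable, as they are in all of our applications.}
$$
\|T_\Sigma f\|_{L^p(\R^n)}\leq CA\,N^{\gamma}\,\|f\|_{L^p(\R^n)}.
$$
\end{theorem}

Every Calder\'on--Zygmund operator with a Dini-smooth kernel is $(1,A)$-dominated, and so is its maximal truncation. The constant $A$ depends only on $d$, the $L^2$ norm, and the size and smoothness constants of the kernel \cite{HRT,Lacey,Lerner}. For $d\geq2$, the principal value convolution with $\Omega(y/|y|)|y|^{-d}$, where $\Omega\in L^\infty(\SS^{d-1})$ has mean zero, is $(s,C_{d,s}\|\Omega\|_\infty)$-dominated for every $s>1$ \cite[Theorem A]{CCDO}. We thus obtain the following.

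\begin{corollary}\label{Cor:Main}
Let $k\geq 2$ and $1<p\leq 2$. Then $\|T_\Sigma\|_{L^p\to L^p}=O(N^\gamma)$ whenever the operators $T^\sigma$ are, with uniformly bounded constants, Calder\'on--Zygmund operators, maximal truncations of such operators, or homogeneous singular integrals with bounded $\Omega$. In particular, Theorem \ref{Thm:KP} holds with $\epsilon=0$.
\end{corollary}

The standard example of a bush of plates shows that nothing better is possible, even for a single smooth kernel.

\begin{theorem}\label{Thm:Lower}
Let $k\geq2$ and $1<p\leq 2$. Let $\Omega\not\equiv0$ be a continuous real function of mean zero on $\SS^{d-1}$, and let every $T^\sigma$ be the principal value convolution with $\Omega(y/|y|)|y|^{-d}$. For every $N\geq 2^k$ there exist $N$ subspaces, with suitable isometries, so that $\|T_\Sigma\|_{L^p\to L^p}\geq cN^\gamma$. Here $c=c(n,d,p,\Omega)>0$.
\end{theorem}

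\subsection{Proof overview and further implications}

\noindent{\bf Low-density averages.} The usual tools for passing from averages to singular integrals are exponential good-$\lambda$ inequalities, such as those of Hunt \cite{Hunt} and of Chang, Wilson and Wolff \cite{CWW}. They involve a union bound over the $N$ subspaces, which costs a power of $\log N$. Hence, even a sharp bound for the averages would not yield Theorem \ref{Thm:Main} in this way. We prove a stronger inequality, which takes into account the set $F_\sigma$ on which each subspace $\sigma$ attains the maximum.

\medskip
\noindent{\bf Definition.} Let $0<\alpha\leq2$. For a Borel set $F\subseteq\R^d$, we put
$$
M^{F,\alpha}\phi(y):=\sup\left\{\av{\phi}_Q\ \middle|\ Q\ni y\ \text{is a cube with}\ |Q\cap F|<\alpha|Q|\right\},
$$
where $\sup\emptyset=0$. For a Borel set $F\subseteq\R^n$, we define $M_\sigma^{F,\alpha}$ by applying this operator on every translate of $\sigma$. That is, $M^{F,\alpha}_\sigma f(x)$ is the supremum of $\av{f(x+O_\sigma\cdot)}_Q$ over the cubes $Q\ni0$ that satisfy $\av{\one_F(x+O_\sigma\cdot)}_Q<\alpha$.\footnote{Since the inequality is strict, the cubes with rational vertices give the same supremum. This takes care of measurability.}

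For a vector $v\neq0$, we define $M_v^{F,\alpha}$ in the same way, using intervals and the map $t\mapsto x+tv$. If $\alpha=2$, the restriction is void and we obtain the uncentered Hardy--Littlewood operators. These are denoted by $M$ and $M_v$.

\begin{theorem}\label{Thm:LowDensity}
Let $1\leq d\leq n-2$, $1<p\leq2$, and $0<\alpha\leq2$. For any set $\Sigma$ of $N$ subspaces of dimension $d$, and any pairwise disjoint Borel sets $F_\sigma\subseteq\R^n$, we have
$$
\left(\sum_{\sigma\in\Sigma}\int_{F_\sigma}\left(M_\sigma^{F_\sigma,\alpha}f\right)^p\right)^{1/p}\leq C_{n,d,p}\,\alpha^\kappa N^\gamma\|f\|_p.
$$
\end{theorem}

The factor $\alpha^\kappa$ is what makes Theorem \ref{Thm:Main} free of logarithms. A sparse bound expresses the singular integral through all the dyadic densities $\alpha$, and this factor makes their contributions summable. We deduce Theorem \ref{Thm:LowDensity}, by a variant of the method of rotations \cite{CZ}, from the following statement about lines.

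\begin{theorem}\label{Thm:Lines}
Let $k\geq2$, $1<p\leq2$, and $0<\beta\leq2$. Let $v_1,\ldots,v_N$ be non-zero vectors, not necessarily distinct, in a $(k+1)$-dimensional subspace $W\subseteq\R^n$. For any pairwise disjoint Borel sets $F_1,\ldots,F_N\subseteq\R^n$, we have
$$
\left(\sum_{i=1}^N\int_{F_i}\left(M_{v_i}^{F_i,\beta}f\right)^p\right)^{1/p}\leq C_{k,p}\,(\beta N)^\gamma\|f\|_p.
$$
\end{theorem}

\noindent{\bf Cutting the space of directions.} The directions in $W$ are the points of a $k$-dimensional space, in which every frequency $\xi$ determines a hyperplane $\{v\cdot\xi=0\}$. We subdivide this space into a hierarchy of simplices, so that each simplex is crossed by only a small fraction of the hyperplanes, as measured by $|\widehat f(\xi)|^2d\xi$.

If the hyperplane of $\xi$ does not cross a simplex, then $|v\cdot\xi|$ is an affine function of $v$ on that simplex. For such frequencies, the Poisson multiplier $e^{-r|v\cdot\xi|}$ is a product of Poisson multipliers in the directions of the vertices. A bounded number of one-dimensional maximal operators then controls all the directions in the simplex, at all scales. The remaining frequencies carry little of the norm of $f$. They are treated one direction at a time, and this is where the low density pays off.

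Dividing the directions into cells, and separating the frequencies whose hyperplanes meet a cell, is the scheme of the almost-orthogonality principles in \cite{ASV,JoonilKim,KP,DPVar}. The factorization is in the spirit of the classical treatment of Poisson integrals over polygonal cones \cite[Chapter III]{SW}. Sorting cubes by the average of a weight (here, of $\one_F$) is a standard device in weighted inequalities; see, e.g., \cite{LPR}.

\medskip
Section \ref{Sec:Prelim} reduces singular integrals to low-density averages and collects the necessary tools. Section \ref{Sec:Lines} proves Theorem \ref{Thm:Lines}, and Section \ref{Sec:Main} derives Theorems \ref{Thm:LowDensity} and \ref{Thm:Main}. The lower bound is given in Section \ref{Sec:Lower}, and the limits of the method are discussed in Section \ref{Sec:Discuss}.

\section{Preliminaries}\label{Sec:Prelim}

Throughout, $C$ denotes a constant that may change from line to line and depends only on the dimensions and the exponents.

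\subsection{A reduction to low-density averages}

\begin{lemma}\label{Lem:Reduction}
Let $1<p<\infty$, $1\leq s<p'$, and $\delta>1-1/s$. Let $T$ be an $(s,A)$-dominated operator on $\R^d$. Then every Borel set $F\subseteq\R^d$, and every bounded, compactly supported function $\phi$, satisfy
$$
\|T\phi\|_{L^p(F)}\leq CA\sum_{m\geq0}2^{m\delta}\left\|M^{F,2^{1-m}}\phi\right\|_{L^p(F)}.
$$
\end{lemma}

\begin{proof}
Fix $q\in(s,p')$ so close to $p'$ that $1/p+1/q-1/s\leq\delta$. By duality, it suffices to bound $\sum_{Q\in\cS}\av{\phi}_Q\av{g}_{s,Q}|Q|$ for a sparse family $\cS$ and a function $g$ that vanishes outside $F$ and satisfies $\|g\|_{p'}\leq1$.

The cubes with $|Q\cap F|=0$ contribute nothing. We split the remaining cubes into the classes
$$
\cS_m:=\left\{Q\in\cS\ \middle|\ 2^{-m}|Q|\leq|Q\cap F|<2^{1-m}|Q|\right\},\qquad m\geq0.
$$
By H\"older's inequality, the contribution of $\cS_m$ is at most
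\begin{equation}\label{Eq:TwoFactors}
\left(\sum_{Q\in\cS_m}\av{\phi}_Q^p|Q|\right)^{1/p}\cdot\left(\sum_{Q\in\cS_m}\av{g}_{s,Q}^{p'}|Q|\right)^{1/p'}.
\end{equation}

To bound the first factor, fix $\lambda>0$ and consider the cubes $Q\in\cS_m$ with $\av{\phi}_Q>\lambda$. By sparseness, their total volume is at most $1/\eta$ times the volume of their union. By Vitali's covering lemma, some pairwise disjoint subfamily of them covers at least a $3^{-d}$-fraction of this union. Each of these disjoint cubes satisfies $|Q|\leq2^m|Q\cap F|$, and $M^{F,2^{1-m}}\phi>\lambda$ holds throughout it. Hence,
$$
\sum_{Q\in\cS_m:\ \av{\phi}_Q>\lambda}|Q|\leq\frac{3^d2^m}{\eta}\left|\left\{y\in F\ \middle|\ M^{F,2^{1-m}}\phi(y)>\lambda\right\}\right|.
$$
Integrating against $p\lambda^{p-1}d\lambda$ bounds the first factor in (\ref{Eq:TwoFactors}) by $C2^{m/p}\|M^{F,2^{1-m}}\phi\|_{L^p(F)}$.

As $g$ vanishes outside $F$, H\"older's inequality gives $\av{g}_{s,Q}\leq2^{(1-m)(1/s-1/q)}\av{g}_{q,Q}$ for all $Q\in\cS_m$. Moreover, since $p'/q>1$, the Hardy--Littlewood theorem yields
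$$
\sum_{Q\in\cS}\av{g}_{q,Q}^{p'}|Q|\leq\frac1\eta\sum_{Q\in\cS}\int_{E_Q}\left(M(|g|^q)\right)^{p'/q}\leq C.
$$
Thus the second factor is at most $C2^{-m(1/s-1/q)}$. The lemma follows by summing over $m$.
\end{proof}

\subsection{Averages along a single direction}

\begin{lemma}\label{Lem:OneLine}
Let $v\in\R^n\setminus\{0\}$, let $F\subseteq\R^n$ be a Borel set, and let $0<\beta\leq2$. Then for all $\lambda>0$,
$$
\left|\left\{x\in F\ \middle|\ M_v^{F,\beta}g(x)>\lambda\right\}\right|\leq\frac{C\beta}{\lambda}\|g\|_1\qquad\text{and}\qquad\int_F\left(M_v^{F,\beta}g\right)^2\leq C\beta\|g\|_2^2.
$$
\end{lemma}

\begin{proof}
By Fubini's theorem we may assume that $n=1$. The set $U=\{M^{F,\beta}g>\lambda\}$ is the union of all the intervals $I$ with $\av{g}_I>\lambda$ and $|I\cap F|<\beta|I|$. Up to a countable set, it is the union of countably many of them. Any finite family of intervals has a subfamily with the same union in which no point is covered more than twice. Passing to the limit, we get
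$$
|F\cap U|\leq2\beta|U|\leq2\beta\,|\{Mg>\lambda\}|.
$$
Both claims now follow from the weak $(1,1)$ bound and the $L^2$ bound for $M$.
\end{proof}

\noindent{\bf Poisson averages.} For $r>0$, let $\mathfrak p_r(t):=r/(\pi(r^2+t^2))$ and
$$
P_{v,r}g(x):=\int_\R g(x+tv)\,\mathfrak p_r(t)\,dt,
$$
and let $P_{v,0}$ be the identity. We normalize the Fourier transform to be unitary, with kernel $(2\pi)^{-n/2}e^{-ix\cdot\xi}$. Then $P_{v,r}$ has the multiplier $e^{-r|v\cdot\xi|}$.

Since $\mathfrak p_r$ is even, decreases on $[0,\infty)$, and has integral $1$, we have $P_{v,r}|g|\leq M_vg$. For $|t|\leq r$ and any $\tau\in\R$, we also have $\mathfrak p_r(t)\geq1/(2\pi r)$ and $\mathfrak p_r(\tau)\leq3\,\mathfrak p_r(\tau-t)$. Hence, every interval $I\ni0$ of length $r$ satisfies
\begin{equation}\label{Eq:Poisson}
\frac1r\int_I|g(x+tv)|\,dt\leq2\pi P_{v,r}|g|(x)\qquad\text{and}\qquad P_{v,r}|g|(x)\leq\frac3r\int_IM_vg(x+tv)\,dt.
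\end{equation}

\subsection{Hierarchical cuttings}

\noindent{\bf Definition.} A {\it simplex} in $\R^k$ is an intersection of at most $k+1$ closed halfspaces that has a non-empty interior; it may be unbounded. A {\it hierarchy} is a sequence $\Xi_0=\{\R^k\},\Xi_1,\ldots,\Xi_J$ of subdivisions of $\R^k$ into finitely many simplices with disjoint interiors, so that each $\Xi_j$ refines $\Xi_{j-1}$. The {\it parent} $\Delta^+$ of $\Delta\in\Xi_j$ is the simplex of $\Xi_{j-1}$ that contains it.

\begin{theorem}[Chazelle \cite{Chazelle}; see also \cite{Matousek}]\label{Thm:Cuttings}
For every $k\geq2$ there exist constants $b>1$ and $C$ so that the following holds. For any finite set $H$ of hyperplanes in general position in $\R^k$, and any integer $J\geq1$ with $b^J\leq|H|$, there is a hierarchy $\Xi_0,\ldots,\Xi_J$ in which $|\Xi_j|\leq Cb^{kj}$, and the interior of each simplex of $\Xi_j$ meets at most $|H|/b^j$ hyperplanes of $H$.
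\end{theorem}

We need this for a continuous distribution of hyperplanes. Let $\AA\subset\R^n$ be a $k$-dimensional affine subspace that avoids the origin, which we identify with $\R^k$. For a simplex $\Delta\subseteq\AA$, denote
$$
X(\Delta):=\left\{\xi\in\R^n\ \middle|\ v\cdot\xi=0\ \text{for some $v$ in the interior of $\Delta$ within $\AA$}\right\}.
$$
Note that $X(\AA)$ contains almost every $\xi\in\R^n$, and that $X(\Delta)\subseteq X(\Delta^+)$.

\begin{corollary}\label{Cor:Cuttings}
For any absolutely continuous probability measure $\nu$ on $\R^n$, and any $J\geq1$, there is a hierarchy $\Xi_0,\ldots,\Xi_J$ in $\AA$ so that $|\Xi_j|\leq Cb^{kj}$, and $\nu(X(\Delta))\leq2b^{-j}$ for all $\Delta\in\Xi_j$.
\end{corollary}

\begin{proof}
The sets $X(\Delta)$ form a semi-algebraic family, parametrized by the coefficients of the halfspaces that define $\Delta$. This family therefore has finite VC-dimension. By the Vapnik--Chervonenkis theorem \cite{VC}, with positive probability the empirical measure of a sufficiently large independent sample from $\nu$ is within $b^{-J}$ of $\nu$ on every set $X(\Delta)$. Since $\nu$ is absolutely continuous, the sample points $\xi$ almost surely determine hyperplanes $\{v\in\AA\mid v\cdot\xi=0\}$ in general position. We apply Theorem \ref{Thm:Cuttings} to these hyperplanes.
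\end{proof}

\section{Proof of Theorem \ref{Thm:Lines}}\label{Sec:Lines}

\subsection{A common majorant}

The following lemma removes from $f$ a small piece that depends on the direction. What remains has all of its Poisson averages below a single function, whose norm does not depend on $N$.

\begin{lemma}\label{Lem:Key}
Let $k\geq2$, and let $v_1,\ldots,v_N$ be non-zero vectors in a $(k+1)$-dimensional subspace $W\subseteq\R^n$. For any $f\in L^2(\R^n)$ and $R\geq1$, there exist functions $G,g_1,\ldots,g_N\in L^2(\R^n)$ so that
\begin{enumerate}
\item $\|G\|_2^2\leq CR^{k-1}\|f\|_2^2$;
\item $\|g_i\|_2^2\leq2R^{-1}\|f\|_2^2$ for every $i$;
\item for every $i$ and every $r>0$, we have $|P_{v_i,r}(f-g_i)|\leq G$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\|f\|_2=1$. Choose a linear functional on $W$ that vanishes on none of the $v_i$, and let $\AA\subset W$ be the $k$-dimensional affine subspace on which it equals $1$. Since $P_{cv,r}=P_{v,|c|r}$ for $c\neq0$, we may rescale the vectors so that they all lie in $\AA$. Fix a bounded simplex $Z\subset\AA$ that contains them.

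Let $J\geq1$ be the least integer with $b^J\geq R$, and apply Corollary \ref{Cor:Cuttings} to $d\nu=|\widehat f(\xi)|^2d\xi$. For $1\leq j\leq J$ and $\Delta\in\Xi_j$, define $f_\Delta$ by
$$
\widehat{f_\Delta}:=\widehat f\cdot\one_{X(\Delta^+)\setminus X(\Delta)}.
$$
By Plancherel's theorem, $\|f_\Delta\|_2^2\leq\nu(X(\Delta^+))\leq2b^{1-j}$.

\medskip
\noindent{\it The function $G_\Delta$.} If $\Delta\cap Z$ is empty, we set $G_\Delta:=0$. Otherwise, $\Delta\cap Z$ is a bounded polytope defined by at most $2k+2$ inequalities. Let $w_1,\ldots,w_\ell$ be its vertices, where $\ell\leq\binom{2k+2}{k}$, and set
$$
G_\Delta:=M_{w_1}M_{w_2}\cdots M_{w_\ell}f_\Delta.
$$
Each $M_w$ is bounded on $L^2(\R^n)$ by an absolute constant, so $\|G_\Delta\|_2^2\leq Cb^{-j}$.

Let $v\in\Delta\cap Z$, and write $v=\sum_ac_aw_a$ with $c_a\geq0$. If $\xi\notin X(\Delta)$, then $w\mapsto w\cdot\xi$ has no zero in the interior of $\Delta$. It is thus either non-negative on all of $\Delta$ or non-positive on all of $\Delta$. In both cases $|v\cdot\xi|=\sum_ac_a|w_a\cdot\xi|$, so that
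$$
e^{-r|v\cdot\xi|}=\prod_{a=1}^\ell e^{-rc_a|w_a\cdot\xi|}.
$$
Since $\widehat{f_\Delta}$ vanishes on $X(\Delta)$, it follows that, almost everywhere,
\begin{equation}\label{Eq:Factor}
|P_{v,r}f_\Delta|=|P_{w_1,rc_1}\cdots P_{w_\ell,rc_\ell}f_\Delta|\leq G_\Delta.
\end{equation}

\medskip
\noindent{\it The functions $G$ and $g_i$.} Put $G:=\sum_{j=1}^J\left(\sum_{\Delta\in\Xi_j}G_\Delta^2\right)^{1/2}$. Since $k\geq2$, we have
\begin{equation}\label{Eq:Geometric}
\|G\|_2\leq C\sum_{j=1}^J\left(b^{kj}\cdot b^{-j}\right)^{1/2}\leq Cb^{(k-1)J/2}\leq CR^{(k-1)/2}.
\end{equation}
For each $i$, choose a chain $\AA=\Delta_0\supseteq\Delta_1\supseteq\ldots\supseteq\Delta_J\ni v_i$ with $\Delta_j\in\Xi_j$, and define $g_i$ by $\widehat{g_i}:=\widehat f\cdot\one_{X(\Delta_J)}$. Then $\|g_i\|_2^2\leq2b^{-J}\leq2/R$. Since the sets $X(\Delta_j)$ are nested and $X(\Delta_0)$ has full measure, we have $f-g_i=\sum_{j=1}^Jf_{\Delta_j}$. Hence, (\ref{Eq:Factor}) yields $|P_{v_i,r}(f-g_i)|\leq\sum_jG_{\Delta_j}\leq G$.
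\end{proof}

\subsection{The analysis}

The left hand side in Theorem \ref{Thm:Lines} is $\|\cM f\|_p$, where $\cM$ denotes the sublinear operator
$$
\cM f:=\sum_{i=1}^N\one_{F_i}\cdot M_{v_i}^{F_i,\beta}f.
$$

\noindent{\bf The case $p=2$.} If $\beta N<1$, then Lemma \ref{Lem:OneLine} already gives
$$
\|\cM f\|_2^2\leq C\beta N\|f\|_2^2\leq C(\beta N)^{(k-1)/k}\|f\|_2^2.
$$
Assume, then, that $\beta N\geq1$. We may take $f\geq0$, and we apply Lemma \ref{Lem:Key} with $R:=(\beta N)^{1/k}$.

For almost every $x$, the following holds simultaneously for all $i$ and all the intervals $I\ni0$ with rational endpoints. With $r=|I|$, the two inequalities in (\ref{Eq:Poisson}) give
\begin{align*}
\frac1r\int_If(x+tv_i)\,dt&\leq2\pi P_{v_i,r}f(x)\leq2\pi G(x)+2\pi P_{v_i,r}|g_i|(x)\\
&\leq2\pi G(x)+\frac{6\pi}{r}\int_IM_{v_i}g_i(x+tv_i)\,dt.
\end{align*}
The same interval $I$ appears on both sides. Taking the supremum over the intervals in which $F_i$ has density less than $\beta$ thus yields
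$$
M_{v_i}^{F_i,\beta}f\leq2\pi G+6\pi M_{v_i}^{F_i,\beta}\left(M_{v_i}g_i\right).
$$
We use the disjointness of the sets $F_i$ for the first term, and Lemma \ref{Lem:OneLine} for the second one:
$$
\|\cM f\|_2^2\leq C\|G\|_2^2+C\beta\sum_{i=1}^N\|M_{v_i}g_i\|_2^2\leq C\left(R^{k-1}+\frac{\beta N}{R}\right)\|f\|_2^2\leq C(\beta N)^{\frac{k-1}{k}}\|f\|_2^2.
$$

\noindent{\bf The case $1<p<2$.} By Lemma \ref{Lem:OneLine}, the operator $\cM$ is of weak type $(1,1)$ with constant $C\beta N$. Let $\vartheta:=2-2/p$, so that $1/p=(1-\vartheta)+\vartheta/2$. The Marcinkiewicz interpolation theorem bounds the $L^p$ norm of $\cM$ by
$$
C(\beta N)^{1-\vartheta}\cdot(\beta N)^{\vartheta\frac{k-1}{2k}}=C(\beta N)^{\frac{k+1-p}{kp}}.
$$
This completes the proof of Theorem \ref{Thm:Lines}. $\Box$

\section{Proof of Theorems \ref{Thm:Main} and \ref{Thm:LowDensity}}\label{Sec:Main}

\noindent{\bf Proof of Theorem \ref{Thm:LowDensity}.} We write every average over a cube as a mean of averages over segments, and show that $F_\sigma$ has low density in most of these segments. We may assume that $f\geq0$.

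\medskip
\noindent{\it A common chart.} By the Cauchy--Binet formula, for each $\sigma$ there is a coordinate projection $\Pi:\R^n\to\R^d$ with $|\det(\Pi O_\sigma)|\geq\binom nd^{-1/2}$. Splitting $\Sigma$ into $\binom nd$ classes, we may assume that the same $\Pi$ serves all $\sigma\in\Sigma$. Put $V_\sigma:=O_\sigma(\Pi O_\sigma)^{-1}$, so that $\Pi V_\sigma$ is the identity on $\R^d$. For any fixed $u\in\SS^{d-1}$, all the vectors $V_\sigma u$ are then non-zero and lie in the subspace $\Pi^{-1}(\R u)$, whose dimension is $k+1$. Hence, Theorem \ref{Thm:Lines} applies to them. With the notation\footnote{Here $du$ is the surface measure. For $d=1$ it is the counting measure on $\{-1,1\}$.}
$$
H_\sigma^\beta(x):=\left(\int_{\SS^{d-1}}\left(M_{V_\sigma u}^{F_\sigma,\beta}f(x)\right)^pdu\right)^{1/p},
$$
integrating its conclusion over $u$ yields
\begin{equation}\label{Eq:H}
\left(\sum_{\sigma\in\Sigma}\int_{F_\sigma}(H_\sigma^\beta)^p\right)^{1/p}\leq C(\beta N)^\gamma\|f\|_p\qquad\text{for all }0<\beta\leq2.
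\end{equation}

\medskip
\noindent{\it Polar coordinates.} Fix $\sigma$, a point $x$, and a cube $Q\ni0$ with $\av{\one_{F_\sigma}(x+O_\sigma\cdot)}_Q<\alpha$. The convex body $D:=\Pi O_\sigma Q$ contains the origin and satisfies ${\rm diam}(D)^d\leq C|D|$. Since $V_\sigma D=O_\sigma Q$, the average of any function $\psi(x+O_\sigma\cdot)$ over $Q$ equals the average of $\psi(x+V_\sigma\cdot)$ over $D$.

Let $\varrho(u):=\max\{t\geq0\mid tu\in D\}$ and $\omega(u):=\varrho(u)^d/(d|D|)$. Then $\omega$ is a probability density on $\SS^{d-1}$, and $\omega\leq C$. Wherever $\varrho(u)>0$, we denote
$$
a(u):=\frac1{\varrho(u)}\int_0^{\varrho(u)}f(x+tV_\sigma u)\,dt,\qquad e(u):=\frac1{\varrho(u)}\int_0^{\varrho(u)}\one_{F_\sigma}(x+tV_\sigma u)\,dt.
$$
We integrate over $D$ in polar coordinates. Bounding the Jacobian $t^{d-1}$ by $\varrho(u)^{d-1}$ gives
\begin{equation}\label{Eq:PolarUp}
\av{f(x+O_\sigma\cdot)}_Q\leq d\int_{\SS^{d-1}}a(u)\,\omega(u)\,du.
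\end{equation}
On the other hand, the integral of $t^{d-1}$ over a subset of $[0,\infty)$ of measure $e(u)\varrho(u)$ is at least $(e(u)\varrho(u))^d/d$. Therefore,
\begin{equation}\label{Eq:PolarDown}
\int_{\SS^{d-1}}e(u)^d\,\omega(u)\,du\leq\av{\one_{F_\sigma}(x+O_\sigma\cdot)}_Q<\alpha.
\end{equation}

Let $0<\beta\leq2$, and call $u$ {\it heavy} if $e(u)\geq\beta$. By (\ref{Eq:PolarDown}), the heavy directions have total $\omega$-measure at most $\alpha\beta^{-d}$. Every $u$ satisfies $a(u)\leq M_{V_\sigma u}^{F_\sigma,2}f(x)$, and every $u$ that is not heavy satisfies $a(u)\leq M_{V_\sigma u}^{F_\sigma,\beta}f(x)$. We split the integral in (\ref{Eq:PolarUp}) accordingly, apply H\"older's inequality to each part, and use that $\omega\leq C$. The resulting bound does not depend on $Q$, so
$$
M_\sigma^{F_\sigma,\alpha}f(x)\leq CH_\sigma^\beta(x)+C\left(\alpha\beta^{-d}\right)^{1/p'}H_\sigma^2(x).
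$$

\medskip
\noindent{\it Choosing $\beta$.} By (\ref{Eq:H}), the left hand side in Theorem \ref{Thm:LowDensity} is at most
$$
C\left(\beta^\gamma+(\alpha\beta^{-d})^{1/p'}\right)N^\gamma\|f\|_p.
$$
With $\beta:=\alpha^{1/(d+\gamma p')}\leq2$, both terms in the parentheses equal $\alpha^\kappa$. $\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{Thm:Main}.} The hypothesis on $s$ means that $1-1/s<\kappa$, so we can fix $\delta$ with $1-1/s<\delta<\kappa$. Since $\kappa<1/p'$, we also have $s<p\leq p'$.

Given $f$, partition $\R^n$, up to a null set, into Borel sets $F_\sigma$ so that $T_\Sigma f=|T_\sigma f|$ on $F_\sigma$. For $z\in\sigma^\perp$, denote $f_{\sigma,z}:=f(z+O_\sigma\cdot)$ and $F_{\sigma,z}:=\{y\in\R^d\mid z+O_\sigma y\in F_\sigma\}$. By Fubini's theorem,
$$
\|T_\Sigma f\|_p=\left(\sum_{\sigma\in\Sigma}\int_{\sigma^\perp}\|T^\sigma f_{\sigma,z}\|_{L^p(F_{\sigma,z})}^p\,dz\right)^{1/p}.
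$$
We apply Lemma \ref{Lem:Reduction} to every pair $(\sigma,z)$, and then use Minkowski's inequality to take the sum over $m$ outside. Together with Theorem \ref{Thm:LowDensity}, this gives
\begin{align*}
\|T_\Sigma f\|_p&\leq CA\sum_{m\geq0}2^{m\delta}\left(\sum_{\sigma\in\Sigma}\int_{F_\sigma}\left(M_\sigma^{F_\sigma,2^{1-m}}f\right)^p\right)^{1/p}\\
&\leq CA\left(\sum_{m\geq0}2^{-m(\kappa-\delta)}\right)N^\gamma\|f\|_p\leq CA\,N^\gamma\|f\|_p.\qquad\Box
\end{align*}

\section{Proof of Theorem \ref{Thm:Lower}}\label{Sec:Lower}

The function $\Omega$ is positive somewhere. Composing all the isometries with a fixed orthogonal map, we may assume that $\Omega(e_1)>0$. Write $y=(y_1,y')\in\R\times\R^{d-1}$. By continuity, there is $c_0>0$ so that the kernel $K(y)=\Omega(y/|y|)|y|^{-d}$ satisfies
\begin{equation}\label{Eq:Kernel}
K(y)\geq c_0\qquad\text{whenever}\quad 1/2\leq y_1\leq3\sqrt{k+1}\ \text{ and }\ |y'|_\infty\leq2c_0.
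\end{equation}

Let $L:=\lfloor N^{1/k}\rfloor\geq2$ and $h:=1/L$. Write the points of $\R^n$ as $x=(x_1,x',z)\in\R\times\R^{d-1}\times\R^k$. For each of the $L^k$ vectors $a\in\{0,h,\ldots,(L-1)h\}^k$, let $\sigma_a$ be the image of the isometry
$$
O_ay:=\left(\frac{y_1}{\sqrt{1+|a|^2}},\ y',\ \frac{y_1a}{\sqrt{1+|a|^2}}\right).
$$
We complete these to $N$ subspaces arbitrarily. Let $f$ be the indicator function of the box $[-h,h]\times[-c_0,c_0]^{d-1}\times[-3h,3h]^k$, so that $\|f\|_p=O(h^{(k+1)/p})$.

Consider any point $x$ with $1\leq x_1\leq2$, $|x'|_\infty\leq c_0$, and $z\in[0,1]^k$. Choose $a$ with $|z/x_1-a|_\infty\leq h$. With $\tau:=x_1-y_1/\sqrt{1+|a|^2}$, we have
$$
x-O_ay=\left(\tau,\ x'-y',\ z-x_1a+\tau a\right).
$$
If $|\tau|\leq h$, then the last block lies in $[-3h,3h]^k$. Hence, $f(x-O_ay)=1$ holds exactly when $|\tau|\leq h$ and $|x'-y'|_\infty\leq c_0$. These points $y$ form a box of volume at least $2h(2c_0)^{d-1}$, on which (\ref{Eq:Kernel}) applies. Thus $T_\Sigma f\geq ch$ on a set of measure $(2c_0)^{d-1}$, for some $c>0$ that does not depend on $N$. It follows that $\|T_\Sigma f\|_p/\|f\|_p$ is at least a constant multiple of
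$$
h^{1-(k+1)/p}=L^{k\gamma}\geq2^{-k\gamma}N^\gamma.\qquad\Box
$$

\section{Discussion}\label{Sec:Discuss}

\noindent{\bf Codimension one.} The assumption $k\geq2$ makes the series in (\ref{Eq:Geometric}) geometric, and it makes $\gamma$ and $\kappa$ positive at $p=2$. It cannot be dropped. For $k=1$ and $p=2$ we have $\gamma=0$, whereas the norm of the planar maximal Hilbert transform is unbounded in $N$ \cite{Kar}.

\medskip
\noindent{\bf Larger exponents.} The example of Section \ref{Sec:Lower} gives the lower bound $cN^\gamma$ for every $p$, and it is natural to expect this to be the correct order throughout $1<p<k+1$. We do not prove this for any $p>2$, since Lemma \ref{Lem:Key} depends on Plancherel's theorem. For the Hardy--Littlewood operator, the full range would imply the Nikodym maximal conjecture in $\R^{k+1}$.

\medskip
\noindent{\bf Directions on a variety.} Kim and Pramanik \cite{KP} also bound the maximal Hilbert transform, again with a loss of $N^\epsilon$, for directions that lie on a given algebraic variety. Our argument does not remove the loss for curved varieties, because the factorization (\ref{Eq:Factor}) requires cells that are polytopes with a bounded number of vertices.

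\end{document}
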